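# The cohomological width of tori in every codimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every continuous map from the $n$-torus to a $q$-dimensional space has a fibre on which the restriction of $H^k(T^n;\mathbb Q)$ has rank at least $\binom{n-O_q(\log n)}{k}$, simultaneously for all $k\le n/(q+1)-O_q(1)$. This range of degrees is optimal up to the additive constant. Consequently, Gromov's total cohomological width of $T^n$ over $\mathbb R^q$ equals $\big((q+1)q^{-q/(q+1)}\big)^n$ up to a polynomial factor. The same holds for powers of a sphere of any dimension. The main tool is a linear filling inequality for group cochains whose values are tensors, measured by slice rank.

## 1. Introduction

For spaces $M$ and $Y$, the *cohomological width* is
$$\operatorname{width}_k(M/Y)=\min_{f:M\to Y}\ \max_{y\in Y}\ \operatorname{rk}\big[H^k(M)\to \check H^k(f^{-1}y)\big],$$
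where $f$ ranges over continuous maps. The total width $\operatorname{width}_*$ is defined in the same way, using all degrees at once. We use complex coefficients, which give the same ranks as $\mathbb Z$ or $\mathbb Q$.

The best previous results that I know are the following.

* Gromov [G2] proved $\operatorname{width}_k(T^n/\mathbb R)\ge(1-2k/n)\binom nk$, using isoperimetry in the exterior algebra.
* For $\dim Y\le q$, Gromov's maximal fibre inequality [G1, G2] (see also [DGPZ]) gives $\operatorname{width}_*(T^n/Y)\ge2^{\lfloor n/(q+1)\rfloor}$. Its proof gives $\operatorname{width}_k(T^n/Y)\ge\binom{\lfloor n/(q+1)\rfloor}{k}$.
* Alagalingam [A] proved $\operatorname{width}_1(T^n/N)=n-q$ for $q$-manifolds $N$. He also proved $\operatorname{width}_p((S^p)^n/N)\ge n-q$ for odd $p\ge n+2$ and orientable $N$. This partly realised Gromov's programme [G2, §4.13] of bounding widths by algebraic filling inequalities.

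Thus for $q,k\ge2$, a fibre was only known to carry a fraction of about $(q+1)^{-k}$ of $H^k(T^n)$, and the exponential growth rate of the total width was unknown. We determine that rate for every $q$.

**Setting.** Fix $p\ge1$. Let $R=H^*((S^p)^n;\mathbb C)$, with generators $x_1,\dots,x_n$ satisfying $x_a^2=0$. Give each generator *weight* one. The weight $k$ part $R_k$ has dimension $\binom nk$.

Let $M$ be a closed smooth manifold with closed $p$-forms, also written $x_1,\dots,x_n$, such that
$$x_a\wedge x_a=0\ \text{ for all }a,\qquad x_1\wedge\dots\wedge x_n\ \text{ is not exact}.\tag{1}$$
Examples are $T^n$, $(S^p)^n$, and any closed oriented manifold that maps to one of these with nonzero degree. For odd $p$ the first condition is automatic. For a map $f:M\to Y$, put
$$r_k(y)=\operatorname{rk}\big[R_k\to\check H^{pk}(f^{-1}y)\big].$$

**Theorem A.** *For every $q\ge1$ there are constants $C$ and $n_0$, depending only on $q$, with the following property. Let $n\ge n_0$, let $M$ satisfy (1), and let $f:M\to Y$ be a continuous map to a metric space of covering dimension at most $q$. Then there is a point $y\in Y$ such that, for all $0\le k\le \frac n{q+1}-C$,*
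$$r_k(y)\ \ge\ n^{-C}\binom nk\qquad\text{and}\qquad r_k(y)\ \ge\ \binom{n-\lceil C\log n\rceil}{k}.$$

**Corollary B.** *Let $Y$ be a manifold or finite polyhedron of dimension $q\ge1$, and put*
$$\lambda_q=(q+1)\,q^{-q/(q+1)}.$$
*For every $p\ge1$ and all $n\ge n_0(q)$,*
$$n^{-O_q(1)}\,\lambda_q^{\,n}\ \le\ \operatorname{width}_*\big((S^p)^n/Y\big)\ \le\ \lambda_q^{\,n}.$$
*Moreover, $\operatorname{width}_{pk}((S^p)^n/Y)$ equals $(1-o(1))\binom nk$ for $k=o(n/\log n)$, and it vanishes for $k>n/(q+1)$.*

For maps $T^n\to\mathbb R^2$, the growth rate is therefore $\lambda_2=1.889\ldots$. The previous lower bound was $2^{1/3}=1.259\ldots$.

In low degrees a separate, elementary argument gives an explicit bound.

**Proposition C.** *Let $p$ be odd, let $M$ satisfy (1), and let $1\le k\le n/(q+1)$. Every continuous map from $M$ to a metric space of dimension at most $q$ has a fibre with $r_k(y)\ge\binom{n-qk}{k}$.*

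The case $k=1$ contains both lower bounds quoted from [A]. It removes the hypothesis $p\ge n+2$ and allows targets that are not manifolds. All our arguments use characteristic zero, and we do not determine the polynomial factor in Corollary B.

**Outline.** If all fibres are small, then each fibre kills an ideal $K\subset R$ of small relative codimension in a weight close to $n/(q+1)$. A Lusternik–Schnirelmann argument gives a contradiction if $x_1\cdots x_n$ can be lifted, coherently over $Y$, to the $(q+1)$-fold derived tensor powers of these ideals (§5). We show that the obstructions vanish after the ideals are shrunk slightly (§4). This follows from a filling inequality for tensors (§3), which rests on a variational lemma about subspaces (§2).

## 2. Making subspaces almost independent

In §§2–3, $G$ is a finite group, acting on its subsets by left translation. Representations are finite-dimensional and unitary. The symbol $\mathbb E$ denotes a uniform average. The stabiliser of a nonempty subset $J\subseteq G$ acts freely on $J$, so it has order at most $|J|$.

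The next lemma is a linear analogue of the "heavy faces" argument for high-dimensional expanders [EK]. The use of a determinant potential is suggested by operator scaling [Gu].

**Lemma 2.1.** *Let $1\le t\le t'$ and $0<\eta<1$. There are constants $B=B(t,\eta)$ and $C=C(t')$ with the following property. Suppose that $|G|\ge4t'$, that $W$ is an irreducible representation, and that $(A_J)_{|J|=t}$ is an equivariant family of subspaces of $W$ with*
$$\alpha:=\mathbb E\dim A_J<\dim W/B.$$
*Then there are a representation $H\supseteq W$ and an equivariant family of subspaces $Z_J\subseteq H$, for $1\le|J|\le t$, such that the sum maps*
$$\pi_S:\bigoplus_{J\subseteq S}Z_J\to H$$
*satisfy:*

1. *$\mathbb E_{|J|=r}\dim Z_J\le B\alpha$ for $1\le r\le t$;*
2. *$\mathbb E_{|S|=r}\dim\ker\pi_S\le C\eta\alpha$ for $r\le t'$;*
3. *for $|S|=t$, the image of $A_S$ in $\operatorname{coker}\pi_S$ has dimension at most $\dim\ker\pi_S$.*

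*Proof.* **Step 1: a minimisation problem.** Put $w_t=1$ and $w_{r-1}=\eta w_r^2$, so that $w_0<\dots<w_t$. Fix $\tau>0$. For $|J|=t$, let $a_J$ be $\tau$ times the orthogonal projection onto $A_J$.

For $0\le|J|<t$, let $(a_J)$ vary over equivariant families of positive semidefinite operators on $W$. Define
$$\mu_J=1+\sum_{I\subseteq J}a_I,\qquad \nu_J=\mu_J-a_J,\qquad \Phi=\sum_{r=0}^tw_r\,\mathbb E_{|J|=r}\log\frac{\det\mu_J}{\det\nu_J}.$$
Every logarithm is nonnegative, and $\mu_J\ge1$. By induction on $|J|$, a bound on $\Phi$ bounds every $\mu_J$. Hence $\Phi$ attains its minimum. Fix a minimiser.

Put $N_L=\nu_L^{-1}-\mu_L^{-1}\ge0$. For $|J|=r<t$, the gradient of $\Phi$ with respect to $a_J$ is $\binom{|G|}r^{-1}\Gamma_J$, where
$$\Gamma_J=w_r\mu_J^{-1}-\sum_{l=r+1}^t w_l\binom lr\,\mathbb E_{L\supset J,\,|L|=l}\,N_L .$$
The gradient is equivariant, so its pairing with a perturbation is unchanged by averaging that perturbation over $G$. Positive perturbations therefore give $\Gamma_J\ge0$. Rescaling all variables gives $\sum_J\binom{|G|}{|J|}^{-1}\operatorname{Tr}(\Gamma_Ja_J)=0$, and hence $\Gamma_Ja_J=0$.

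From $\Gamma_J\ge0$ we obtain
$$\mathbb E_{u\notin J}\,N_{J\cup\{u\}}\ \le\ \eta\,w_{r+1}\,\mu_J^{-1}.\tag{2}$$

Since $\Gamma_Ja_J=0$, the positive semidefinite operator $w_r-\mu_J^{1/2}\Gamma_J\mu_J^{1/2}$ has eigenvalue $w_r$ with multiplicity at least $\operatorname{rk}a_J$. For $L\supsetneq J$ we have $N_L\le\nu_L^{-1}\le\mu_J^{-1}$ and $\operatorname{rk}N_L=\operatorname{rk}a_L$. Thus $\operatorname{Tr}(\mu_JN_L)\le\operatorname{rk}a_L$.

Write $s_r=\mathbb E_{|J|=r}\operatorname{rk}a_J$. Taking traces gives
$$w_rs_r\le\sum_{l>r}\binom lr w_ls_l.$$
Since $w_ts_t=\alpha$, downward induction yields
$$w_rs_r\le C_1(t)\,\alpha\qquad(0\le r\le t).\tag{3}$$
Put $B=C_1/w_0$. The invariant operator $a_\emptyset$ has rank less than $\dim W$, so it is zero.

**Step 2: dilation.** Let $H=W\oplus\bigoplus_{1\le|J|\le t}W_J$, where $W_J=\{v_J:v\in W\}$ is a copy of $W$ and $g(v_J)=(gv)_{gJ}$. Put
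$$E_J=\sum_{\emptyset\ne I\subseteq J}\big\{a_I^{1/2}v+v_I:\ v\in\operatorname{im}a_I\big\},\qquad E_J^-=\sum_{I\subsetneq J}E_I.$$
Let $Z_J$ be the orthogonal complement of $E_J^-$ in $E_J$, and let $\Pi_J$ be the orthogonal projection onto $Z_J$. The sum defining $E_J$ is direct, so
$$\dim Z_J=\operatorname{rk}a_J,\qquad \dim E_J=\sum_{I\subseteq J}\dim Z_I.\tag{4}$$

The least squares identity $\min_v(\|\xi-Fv\|^2+\|v\|^2)=\langle\xi,(1+FF^*)^{-1}\xi\rangle$ applies to both $E_J$ and $E_J^-$. For $\xi\in W$ it gives
$$\operatorname{dist}(\xi,E_J)^2=\langle\xi,\mu_J^{-1}\xi\rangle,\qquad \|\Pi_J\xi\|^2=\langle\xi,N_J\xi\rangle.\tag{5}$$

**Step 3: near-orthogonality.** Let $(I,L)$ be a random pair of distinct sets with prescribed $|I|$, $|L|$ and $|I\cap L|$. We claim that
$$\mathbb E\operatorname{Tr}(\Pi_I\Pi_L)\le2C_1\eta\alpha.\tag{6}$$
If one set contains the other, then $Z_I\perp Z_L$. Otherwise, assume by symmetry that $l=|L|\le|I|=i$. Write $L=J\cup\{u\}$ with $u$ a random element of $L\setminus I$. Given $I$ and $J$, the element $u$ is uniform outside $I\cup J$.

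Take a unit vector $\zeta\in Z_I$. Obtain $\zeta'$ by deleting its $W_F$-coordinates for all $F\not\subseteq J$. Only coordinates with $F\subseteq I$ can be nonzero, and $I\cap L\subseteq J$. The deleted part is therefore orthogonal to $E_L$.

Subtracting an element of $E_J$ from $\zeta'$ leaves a vector $\xi\in W$ that does not depend on $u$. Since $E_J\perp Z_L$,
$$\Pi_L\zeta=\Pi_L\xi,\qquad\langle\xi,\mu_J^{-1}\xi\rangle=\operatorname{dist}(\zeta',E_J)^2\le1.$$
The element $u$ ranges over at least half of $G$. So (2) and (5) give $\mathbb E_u\|\Pi_L\zeta\|^2\le2\eta w_l\le2\eta w_i$. Summing over an orthonormal basis of $Z_I$ and using (3) proves (6).

**Step 4: passing to the limit.** Let $\tau\to\infty$ along a sequence on which all $Z_J$ and $E_J$ have constant dimension and converge. Keep the same names for the limits. Assertion 1 follows from (3) and (4), and inequality (6) persists.

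The operator $\pi_S^*\pi_S-1$ has zero diagonal blocks and equals $-1$ on $\ker\pi_S$. Taking its squared Hilbert–Schmidt norm gives
$$\dim\ker\pi_S\le\sum_{I\ne L,\ \ I,L\subseteq S}\operatorname{Tr}(\Pi_I\Pi_L).$$
This proves assertion 2.

For $|S|=t$, the spaces $\{\sqrt\tau\,v+v_S:v\in A_S\}$ converge to $A_S$. Hence the limit $E_S$ contains both $A_S$ and $\operatorname{im}\pi_S$. By (4), $\dim(E_S/\operatorname{im}\pi_S)=\dim\ker\pi_S$. This proves assertion 3. ∎

## 3. A filling inequality for tensors

Fix irreducible representations $W_0,\dots,W_q$ of $G$ and an arbitrary representation $U$. Put $\mathcal M=W_0\otimes\dots\otimes W_q\otimes U$.

For any vector spaces $X_l$ and any $\theta\in X_0\otimes\dots\otimes X_q\otimes U$, define
$$\operatorname{sr}(\theta)=\min\Big\{\sum_l\frac{\dim A_l}{\dim W_l}\ :\ A_l\subseteq X_l,\ \ \theta\mapsto0\text{ in }\bigotimes_l(X_l/A_l)\otimes U\Big\}.$$
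This is a normalised version of Tao's slice rank [Tao]. It is subadditive, and it is at most $1$ on $\mathcal M$. It does not increase under *product maps* $F_0\otimes\dots\otimes F_q\otimes F$.

**Lemma 3.1.** *Every nonzero invariant $\theta\in\mathcal M$ has $\operatorname{sr}(\theta)=1$.*

*Proof.* Take subspaces $A_l$ as in the definition, and let $P_l$ be the orthogonal projection onto $A_l$ in the $l$-th factor. These projections commute, and $\prod(1-P_l)\theta=0$. Hence $\|\theta\|^2\le\sum_l\langle\theta,P_l\theta\rangle$. Averaging $P_l$ over $G$ and applying Schur's lemma gives $\langle\theta,P_l\theta\rangle=\frac{\dim A_l}{\dim W_l}\|\theta\|^2$. ∎

A *cochain of arity $r$* is an alternating, $G$-equivariant function on $G^r$. A cochain of arity $0$ is an invariant vector. The coboundary is
$$\delta c(g_0,\dots,g_r)=\sum_i(-1)^ic(g_0,\dots,\widehat{g_i},\dots,g_r).$$
For an $r$-set $S$, the value $c(S)$ is defined up to sign. Put $\operatorname{sr}(c)=\mathbb E_{|S|=r}\operatorname{sr}(c(S))$. Then $\operatorname{sr}(\delta c)\le(r+1)\operatorname{sr}(c)$.

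**Theorem 3.2.** *For $r\ge1$ there is a constant $C(q,r)$, independent of $G$ and of the representations, with the following property. For every $\mathcal M$-valued cochain $c$ of arity $r$, there is a cochain $b$ of arity $r-1$ with*
$$\operatorname{sr}(c-\delta b)\le C(q,r)\operatorname{sr}(\delta c).$$

For matrices and $r=1$, this is closely related to theorems on almost invariant subspaces [KP, PR]. Cohomology modulo elements of low rank was studied in [KZ]. The random cones below adapt Gromov's random filling [G2].

*Proof.* The averaged cone $b=|G|^{-1}\sum_uc(u,\cdot)$ satisfies $c-\delta b=|G|^{-1}\sum_u\delta c(u,\cdot)$. Thus cocycles of positive arity are coboundaries, and the theorem holds for groups of bounded order. Put $t=r+1$ and $t'=t+q+1$, and assume $|G|\ge4t'$.

It suffices to prove the following.

> **Claim.** If $z$ is a cocycle of arity $t$ and $\varepsilon=\operatorname{sr}(z)$, there is a cochain $c'$ with $\operatorname{sr}(c')=O_{q,r}(\varepsilon)$ and $\operatorname{sr}(z-\delta c')\le\varepsilon/2$.

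Indeed, apply the claim repeatedly, starting with $z=\delta c$. The process terminates because $\operatorname{sr}$ takes finitely many values. Summing a geometric series gives $c''$ with $\delta c''=\delta c$ and $\operatorname{sr}(c'')=O(\operatorname{sr}(\delta c))$. Then $c-c''$ is a cocycle, hence a coboundary.

**Setup.** Choose optimal subspaces for $z(S)$ at one set $S$ in each orbit, sum them over the stabiliser, and translate. This gives equivariant families $A_{l,S}$ such that $z(S)$ vanishes modulo the $A_{l,S}$ and
$$\sum_l\mathbb E\dim A_{l,S}/\dim W_l\le t\varepsilon.$$
Let $\eta=\eta(q,r)$ be chosen below, and let $B=B(t,\eta)$. If $Bt\varepsilon\ge1$, any primitive of $z$ proves the claim. Otherwise apply Lemma 2.1 for each $l$, obtaining $H_l$, $Z_{l,J}$ and $\pi_{l,S}$.

Let $X_l(S)$ be the two-term complex
$$\bigoplus_{J\subseteq S}Z_{l,J}\xrightarrow{\ \pi_{l,S}\ }H_l$$
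in degrees $1$ and $0$. Put $X(S)=X_0(S)\otimes\dots\otimes X_q(S)\otimes U$, with differential $\partial$. It is a subcomplex of $X=X(G)$, and it lives in degrees $0,\dots,q+1$.

Call an $X$-valued cochain $x$ *supported* if $x(S)\in X(S)$ for every $S$. The commuting operators $\delta$ and $\partial$ preserve supported cochains. In this proof, $x\approx x'$ means $\operatorname{sr}(x-x')\le C\eta\varepsilon$, where $C$ depends only on $q$ and $r$, and **not on $\eta$**.

**(a) The operator $\partial$ is almost exact.** Let $e_{l,S}$ be the orthogonal projection of $X_l(S)$ onto $\ker\pi_{l,S}\oplus(\operatorname{im}\pi_{l,S})^\perp$. The Moore–Penrose inverse of $\pi_{l,S}$ is a homotopy between $1$ and $e_{l,S}$. Tensoring these homotopies gives an equivariant family $\Sigma_S$ with
$$\partial\Sigma_S+\Sigma_S\partial=1-e_S,\qquad e_S=e_{0,S}\otimes\dots\otimes e_{q,S}\otimes1.$$
Both $\partial$ and $\Sigma_S$ are sums of $q+1$ product maps. We apply $\Sigma$ and $e$ to supported cochains pointwise.

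Suppose that $x\in X(S)$ has positive degree. Then every component of $e_Sx$ has a factor in some $\ker\pi_{l,S}$, so
$$\operatorname{sr}(e_Sx)\le\sum_l\dim\ker\pi_{l,S}/\dim W_l.$$
The same bound holds for $x=z(S)$, by assertion 3 of the lemma. By assertion 2, we get $ez\approx0$, and $ex\approx0$ for every supported cochain $x$ of positive degree and arity at most $t'$.

**(b) The operator $\delta$ is exact with a linear bound.** Let $x$ be supported, of positive degree and of arity less than $t'$. We construct a supported cochain $hx$ with
$$\operatorname{sr}(x-\delta hx)=O_{q,r}(\operatorname{sr}(\delta x)).\tag{7}$$

The space $X$ is a direct sum indexed by tuples $(J_0,\dots,J_q)$, where $J_l=\emptyset$ stands for the summand $H_l$. Let $\mathrm{pr}_J$ project onto the summands with $\bigcup J_l=J$. For $|J|\le t'$, it is a sum of boundedly many product maps. In positive degree only nonempty $J$ occur.

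For one $J$ in each orbit with $1\le|J|\le t'$, pick a uniformly random $u\notin J$ and put $V_J=\operatorname{Stab}(J)\,u$. Extend equivariantly. Then $V_J\cap J=\emptyset$, and each element of $G$ lies in $V_J$ with probability at most $|J|/(|G|-|J|)$. Define
$$hx(S)=\sum_{\emptyset\ne J\subseteq S}\frac1{|V_J|}\sum_{u\in V_J}\mathrm{pr}_J\,x(u,S).$$
For $u\notin J$, the term $\mathrm{pr}_Jx(u,S)$ vanishes unless $J\subseteq S$. So on each $J$-component, $h$ is an average of ordinary cone operators. Hence $\delta h+h\delta=1$. Finally,
$$\operatorname{sr}(h\delta x(S))\le O_{q,r}(1)\sum_{J\subseteq S}\ \sum_{u\in V_J}\operatorname{sr}(\delta x(u,S)).$$
Averaging over $S$ and over the random choices shows that some choice satisfies (7).

**(c) A diagram chase.** Put $z_1=\Sigma z$ and $z_{j+1}=\Sigma\delta z_j$. The cochain $z_j$ has degree $j$ and arity $t+j-1$. By (a) and induction,
$$\partial z_1\approx z,\qquad \partial z_{j+1}=\delta z_j-e\delta z_j-\Sigma\delta\partial z_j\approx\delta z_j .$$
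For degree reasons, $z_{q+2}=0$.

Set $y_{q+2}=0$. By downward induction we find supported cochains $y_j$ of degree $j$ with
$$z_j\approx\delta y_j+\partial y_{j+1}\qquad(1\le j\le q+1).$$
Indeed, the previous step gives $\delta(z_j-\partial y_{j+1})\approx\partial(z_{j+1}-\delta y_{j+1})\approx0$, so (7) applies.

It follows that $z\approx\delta\partial y_1$. Let $c'$ be the projection of $\partial y_1$ to $\mathcal M$. This projection is an equivariant product map, so $z\approx\delta c'$. Choose $\eta$ small enough that this implies $\operatorname{sr}(z-\delta c')\le\varepsilon/2$.

The tensor $\partial y_1(S)$ vanishes modulo the subspaces $\operatorname{im}\pi_{l,S}$. Assertion 1 of the lemma therefore gives $\operatorname{sr}(c')\le2^tBt\varepsilon$. This proves the claim. ∎

## 4. Tensor powers of large ideals

### The complex

Modules and ideals are graded by weight. Signs follow the Koszul rule for the total degree, which is $p\cdot(\text{weight})-(\text{homological degree})$.

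Write $x_{a,l}$ for the copy of $x_a$ in the $l$-th factor of $R^{\otimes(q+1)}$, where $0\le l\le q$. We use Tate's resolution [Tate]. For $1\le a\le n$ and $1\le l\le q$, adjoin a generator $y_{a,l}$ of weight and homological degree $1$. If $p$ is even, also adjoin $y'_{a,l}$ of weight and homological degree $2$. Put
$$dy_{a,l}=x_{a,l}-x_{a,0},\qquad dy'_{a,l}=(x_{a,l}+x_{a,0})\,y_{a,l}.$$
Let $D$ be the free graded-commutative algebra on the new generators, and put $\mathcal T=R^{\otimes(q+1)}\otimes D$.

Then $\mathcal T$ is a free resolution of $R$ over $R^{\otimes(q+1)}$. For $n=q=1$, this holds because the annihilator of $x_{1,1}-x_{1,0}$ is generated by $x_{1,1}+(-1)^px_{1,0}$, and conversely. The general case follows by taking tensor products. Consequently,
$$\mathcal T(K_0,\dots,K_q)=K_0\otimes\dots\otimes K_q\otimes D$$
computes the derived tensor product over $R$ of the modules $K_0,\dots,K_q$.

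For an ideal $K$, let $T(K)$ be the weight $n$ part of $\mathcal T(K,\dots,K)$. Augment it by the multiplication map $d:T_0(K)\to T_{-1}=R_n$. Write $\mathfrak m^k=R_{\ge k}$ and $T^k=T(\mathfrak m^k)$. For $i\ge0$,
$$T^k_i=\bigoplus_{k_l\ge k,\ \ \sum k_l=n-i}R_{k_0}\otimes\dots\otimes R_{k_q}\otimes D_i.\tag{8}$$

Fix a constant $\omega$, to be chosen in terms of $q$. Call $k$ *admissible* if
$$q<n-(q+1)k\le\omega.$$
From now on $n$ is large, and $a\lesssim b$ means $a\le n^{C}b$ with $C=C(q,\omega)$.

**Lemma 4.1.** *For admissible $k$, the augmented complex $T^k$ is exact in degrees at most $q$.*

*Proof.* Resolve each factor $\mathfrak m^k$ by $R\to R/\mathfrak m^k$. This gives an exact sequence of complexes
$$0\to\mathcal T(\mathfrak m^k,\dots,\mathfrak m^k)\to\mathcal T\to\mathcal C^1\to\dots\to\mathcal C^{q+1}\to0.$$
Each summand of $\mathcal C^j$ computes the derived tensor product of $j$ copies of $R/\mathfrak m^k$. Computing this product by the same construction with only $j$ factors shows that $H_h(\mathcal C^j)$ has weights at most $j(k-1)+h$. For $h\le q+j$, this is less than $n$. Hence, in weight $n$, the first map induces an isomorphism on homology in degrees at most $q$. ∎

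Let $G$ be the group of signed permutations of $x_1,\dots,x_n$. Each $R_j$ is irreducible, because its monomials afford distinct characters of the subgroup of sign changes and are permuted transitively up to sign. The group acts on $T^k$. We twist this action by the character of $R_n$, so that $G$ acts trivially on $T_{-1}$.

Let $U$ be a finite-dimensional vector space with trivial action. By (8), $\operatorname{Hom}(T_i^k,U)$ is a sum of boundedly many representations of the type considered in §3. Define $\operatorname{sr}$ on it by summing over these blocks. For $i=-1$, take all $W_l$ to be trivial, so that $\operatorname{sr}$ equals $1$ on every nonzero element. Theorem 3.2 applies block by block. Restriction from $T^k$ to $T^{k'}$, for $k'\ge k$, does not increase $\operatorname{sr}$.

Call a map between the spaces (8), in homological degrees at most $q+1$, *cheap* if each of its blocks is a sum of $\lesssim1$ product maps. The differential is cheap in positive degrees, and so is the action of each $g\in G$. The dimensions of the $R_j$ that occur differ by polynomial factors. Hence
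$$\operatorname{sr}(\theta\circ F)\lesssim\operatorname{sr}(\theta)\quad\text{for cheap }F.$$
Write $d^*\theta=\theta\circ d$. Then $\operatorname{sr}(d^*\theta)\lesssim\operatorname{sr}(\theta)$, trivially so when $i=-1$.

### The action of $G$ is cheaply homotopic to the identity

**Lemma 4.2.** *Let $k$ and $k+2$ be admissible, and let $g\in G$. There are cheap maps $h:T_i^{k+2}\to T_{i+1}^k$, for $0\le i\le q$, such that $g-1=dh+hd$. Here $h=0$ on $T_{-1}$.*

*Proof.* Write $\mathcal T=\bigotimes_a\mathcal T_{(a)}$, where $\mathcal T_{(a)}$ involves only the generators with index $a$. Let $e_a$ denote the weight in this factor. We work in total weight $\sum e_a=n$.

The homology of $\mathcal T_{(a)}$ is spanned by $1$ and $x_{a,0}$. So there are a weight-preserving chain projection $P_a$ onto this span and a weight-preserving homotopy $\kappa_a$ with
$$1-P_a=d\kappa_a+\kappa_ad.$$
Any operator involving only two indices $a,b$ is a bounded sum of product maps, as one sees by expanding it in matrix units. It changes each $k_l$ by at most $2$.

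Let $Q_a$ be the projection onto $e_a=0$. We first give it a cheap null-homotopy. If $e_a=0$, the rational function
$$\varphi(s)=\prod_{c\ne a}(s-c)^{1-e_c}$$
is asymptotic to $1/s$ at infinity. Its finite residues therefore sum to $1$.

Let $\rho_b$ act on multiweight $(e_c)$ by $\operatorname{Res}_{s=b}\varphi$ if $e_a=0$, and by zero otherwise. This is a chain map. It vanishes unless $e_b\ge2$, so $\rho_bP_b=0$. Hence
$$Q_a=\sum_b\rho_b=\sum_b\rho_b(1-P_b),$$
and $\sum_b\rho_b\kappa_b$ is a null-homotopy of $Q_a$.

To see that $\rho_b$ is cheap, consider a monomial $x_{S_0}\otimes\dots\otimes x_{S_q}\otimes m$. The condition $e_a=0$ is a separate condition on each tensor factor. When it holds, $\varphi$ is the product of the functions $\prod_{c\in S_l}(s-c)^{-1}$ and one function depending only on $m$. Each has a pole of bounded order at $b$. The residue is thus a bounded sum of products of their Laurent coefficients. So $\rho_b$ is a bounded sum of diagonal product maps.

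Now let $g$ be a signed permutation involving only the indices $a\ne b$. The image of
$$F=(1-Q_a)(1-Q_b)P_aP_b$$
lies in $x_{a,0}x_{b,0}\cdot\bigotimes_{c\ne a,b}\mathcal T_{(c)}$. The twisted action of $g$ is trivial there. Hence $g-1=(g-1)(1-F)$. Telescoping the four factors of $F$ gives a cheap null-homotopy of $1-F$ that changes each $k_l$ by at most $2$.

Finally, every $g\in G$ is a product $g_1\cdots g_s$ of at most $2n$ such elements. The lemma follows from
$$g-1=\sum_j(g_1\cdots g_{j-1})(g_j-1),$$
since each group element acts on each block by a single product map. ∎

### Exactness with bounds

**Proposition 4.3.** *Let $0\le i<q$, and let $k$ and $k'=k+2^{i+1}$ be admissible. For every $\theta\in\operatorname{Hom}(T_i^k,U)$, there is $\psi\in\operatorname{Hom}(T_{i-1}^{k'},U)$ with*
$$\operatorname{sr}\big(\theta|_{T^{k'}}-d^*\psi\big)\lesssim\operatorname{sr}(d^*\theta).$$
*The implied constant is independent of $U$.*

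*Proof.* In degree $-1$, Lemmas 3.1 and 4.1 give
$$\operatorname{sr}(\theta)\le\operatorname{sr}(d^*\theta).\tag{9}$$
We use induction on $i$. Put $\varepsilon=\operatorname{sr}(d^*\theta)$, and now write $x\approx x'$ for $\operatorname{sr}(x-x')\lesssim\varepsilon$.

Pointwise choices of approximate $d^*$-primitives of a cochain can be assembled into a cochain. Make the choice at one set in each orbit, average it with signs over the stabiliser, and translate. This increases the error by at most a factor equal to the arity.

Let $\theta_0(g)=g\theta$, a cochain of arity one. Lemma 4.2, applied to $g^{-1}$, gives
$$g\theta-\theta=(d^*\theta)h+d^*(\theta h).$$
So, after restricting to $T^{k+2}$, there is a cochain $\theta_1$ with $\delta\theta_0\approx d^*\theta_1$.

Then $d^*\delta\theta_1\approx0$. Apply the inductive hypothesis pointwise in degrees $i-1,\dots,0$, and then apply (9). We obtain cochains $\theta_j$ of arity $j+1$, with values in $\operatorname{Hom}(T_{i-j},U)$, such that
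$$\delta\theta_j\approx d^*\theta_{j+1}\quad(0\le j\le i),\qquad\delta\theta_{i+1}\approx0.$$
In total, $k$ has increased by $2+\sum_{j=0}^{i-1}2^{j+1}=2^{i+1}$.

Set $b_{i+2}=0$. By downward induction we find cochains $b_j$ of arity $j$ with
$$\theta_j\approx\delta b_j+d^*b_{j+1}\qquad(0\le j\le i+1).$$
Indeed, the previous step gives $\delta(\theta_j-d^*b_{j+1})\approx0$, so Theorem 3.2 applies.

Evaluate the relation for $j=0$ at the identity of $G$. This gives $\theta\approx b_0+d^*\psi$, with $b_0$ invariant and $d^*b_0\approx0$. If $d^*b_0=0$, then $b_0$ is $d^*$-exact by Lemma 4.1, and we are done. Otherwise Lemma 3.1 gives $1\lesssim\varepsilon$, and the proposition holds with $\psi=0$. ∎

For an ideal $K$, put $\varepsilon_k(K)=\dim(R/K)_k/\binom nk$. Since $\dim(R/K)_{j+1}\le n\dim(R/K)_j$, we have $\varepsilon_{j+1}(K)\le n^2\varepsilon_j(K)$. Put $c=2^q$.

**Corollary 4.4.** *Let $k$ be admissible, and let $K\subseteq\mathfrak m^k$ be an ideal.*

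1. *If $T_0(K)\to R_n$ is not onto, then $1\lesssim\varepsilon_k(K)$.*
2. *If $k+c$ is admissible and $0\le i<q$, there is an ideal $K'\subseteq K\cap\mathfrak m^{k+c}$ such that $\varepsilon_{k+c}(K')\lesssim\varepsilon_k(K)$ and the map $H_iT(K')\to H_iT(K)$ is zero.*

*Proof.* A map on $T_j^k$ that vanishes on $T_j(K)$ has $\operatorname{sr}\lesssim\varepsilon_k(K)$. Applying this and Lemma 3.1 to the augmentation proves assertion 1.

For assertion 2, let $\theta$ be the quotient map $T_i^k\to U=T_i^k/dT_{i+1}(K)$. Then $d^*\theta$ vanishes on $T_{i+1}(K)$. By Proposition 4.3, there are a map $\psi$ and subspaces $L_j\subseteq R_j$, for $k+c\le j\le k+c+\omega$, with two properties:

* each $L_j$ has relative codimension $\lesssim\varepsilon_k(K)$;
* $\theta-d^*\psi$ vanishes on every $L_{k_0}\otimes\dots\otimes L_{k_q}\otimes D_i\subseteq T_i^{k+c}$.

For $j\ge k+c$, define
$$K'_j=\{a\in K_j:\ aR_{j'-j}\subseteq L_{j'}\text{ whenever }j\le j'\le k+c+\omega\}.$$
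These spaces form an ideal. The conditions need only be checked on polynomially many monomials, so $\varepsilon_{k+c}(K')\lesssim\varepsilon_k(K)$.

If $z\in T_i(K')$ is a cycle, then $\theta(z)=\psi(dz)=0$. Thus $z\in dT_{i+1}(K)$. ∎

## 5. Proof of Theorem A

Put
$$k=\lfloor n/(q+1)\rfloor-1-q(q+1)c,\qquad\omega=(q+1)\big(2+q(q+1)c\big).$$
All integers from $k$ to $k+q(q+1)c$ are admissible. Let $K_y$ be the kernel of $R\to\check H^*(f^{-1}y)$. Suppose that
$$\varepsilon_k(K_y)<n^{-C_0}\quad\text{for all }y,\tag{10}$$
where $C_0=C_0(q)$ is sufficiently large. We show that $x_1\wedge\dots\wedge x_n$ is exact.

**Step 1: covers.** By continuity of Čech cohomology, each $y$ has a neighbourhood on whose preimage all forms in $K_y$ are exact. Take a sufficiently fine finite open cover $(V_v)$ of the compact space $f(M)$, of multiplicity at most $q+1$. Its nerve $N$ has dimension at most $q$.

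For each simplex $\sigma$ of $N$, put $U_\sigma=\bigcup_{v\in\sigma}f^{-1}V_v$. By fineness, there is a point $y(\sigma)$ such that all forms in $K_{y(\sigma)}$ are exact on $U_\sigma$.

A partition of unity gives a map $M\to N$. Let $O_\sigma$ be the preimage of the open star of the barycentre of $\sigma$ in the barycentric subdivision. The sets $O_\sigma\subseteq U_\sigma$ cover $M$. Several of them can meet only if their indices form a chain $\sigma_0\subsetneq\dots\subsetneq\sigma_j$. In particular $j\le q$.

**Step 2: a diagram of ideals.** Order the pairs $(\sigma,j)$, for $0\le j\le q$, by
$$(\sigma,j)\preceq(\tau,j')\iff\sigma\supsetneq\tau,\ \text{ or }\ \sigma=\tau\text{ and }j\le j'.$$
We define ideals $K(\sigma,j)$ by induction on $h=\dim\sigma$. Start with
$$K(\sigma,q)=K_{y(\sigma)}\cap\mathfrak m^{k+hqc}\cap\bigcap_{\tau\subsetneq\sigma}K(\tau,0).$$
For $j=q,\dots,1$, Corollary 4.4(2) gives an ideal $K(\sigma,j-1)\subseteq K(\sigma,j)$ such that
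$$H_{j-1}T(K(\sigma,j-1))\to H_{j-1}T(K(\sigma,j))\quad\text{is zero}.\tag{11}$$

These ideals increase along $\preceq$. Each is obtained by a number of intersections and shrinkings that is bounded in terms of $q$. Hence
$$\varepsilon_{k+(h+1)qc}(K(\sigma,0))\lesssim n^{-C_0},$$
with an implied constant independent of $C_0$ and $N$. If $C_0$ is large enough, Corollary 4.4(1) shows that
$$T_0(K(\sigma,0))\to R_n\quad\text{is onto}.\tag{12}$$

**Step 3: a coherent lift of the top class.** View $K$ as a diagram of $R$-modules on this poset. The free diagram on a generator at $\alpha$ is a shifted copy of $R$ at each $\beta\succeq\alpha$, and zero elsewhere. Choose a resolution $P\to K$ by direct sums of free diagrams. Each $P(\alpha)$ is then a free resolution of $K(\alpha)$.

Put $\Theta=P\otimes_R\dots\otimes_RP$, with $q+1$ factors, formed objectwise. There are natural quasi-isomorphisms
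$$\mathcal T(K,\dots,K)\leftarrow\mathcal T(P,\dots,P)\to\Theta,$$
compatible with the augmentations to $R$. So (11) and (12) also hold for the augmented weight $n$ part of $\Theta$.

For each chain $\sigma_0\subsetneq\dots\subsetneq\sigma_j$, we construct an element
$$\phi_j(\sigma_0,\dots,\sigma_j)\in\Theta_j(\sigma_0,j)$$
of weight $n$. We require that $\phi_0(\sigma)$ augment to $x_1\cdots x_n$, and that $d\phi_j=\check\delta\phi_{j-1}$ for $j\ge1$. Here $\check\delta$ is the Čech coboundary.

The elements $\phi_0$ exist by (12). For $j\ge1$, every term of $\check\delta\phi_{j-1}(\sigma_0,\dots,\sigma_j)$ maps naturally into $\Theta(\sigma_0,j-1)$. Their sum is a cycle of the augmented complex. By (11), it bounds in $\Theta(\sigma_0,j)$. This gives $\phi_j$.

**Step 4: the Lusternik–Schnirelmann argument.** The de Rham algebras $\Omega(\sigma,j)=\Omega^*(U_\sigma;\mathbb C)$ form a diagram under restriction. By (1), they are graded-commutative differential $R$-algebras. Let $\iota:P\to K\to\Omega$ be the natural chain map.

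Each free generator of $P_0$, located at $(\sigma,j)$ say, maps to an exact form on $U_\sigma$. Choose a primitive for each. This defines a natural $R$-linear map $s:P\to\Omega$ of total degree $-1$, which we take to be zero on $P_{>0}$. The chain map
$$\iota'=\iota-ds-sd$$
vanishes on $P_0$.

Tensor powers followed by the wedge product give two chain maps $\iota^{\otimes},\iota'^{\otimes}:\Theta\to\Omega$. They are naturally homotopic, by
$$\mathcal H=\sum_{l=0}^q\iota'^{\otimes l}\otimes s\otimes\iota^{\otimes(q-l)}.$$
In homological degree at most $q$, each summand of $\Theta$ has at least one of its $q+1$ factors in $P_0$. So $\iota'^{\otimes}$ vanishes there, and
$$\iota^\otimes=d\mathcal H+\mathcal Hd\quad\text{on the unaugmented complex }\Theta_{\le q}.$$

Put $\psi_j=\mathcal H\phi_j$, restricted to $O_{\sigma_0}\cap\dots\cap O_{\sigma_j}\subseteq U_{\sigma_0}$. Since $\iota^\otimes$ vanishes in positive homological degrees,
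$$d\psi_0=x_1\wedge\dots\wedge x_n,\qquad d\psi_j=-\check\delta\psi_{j-1}\quad(1\le j\le q).$$
Also $\check\delta\psi_q=0$, because there are no longer chains. With suitable signs, the $\psi_j$ therefore form a primitive of $x_1\wedge\dots\wedge x_n$ in the Čech–de Rham complex of the cover $(O_\sigma)$. This contradicts (1).

**Step 5: lower degrees.** So (10) fails, and some $y$ has $r_k(y)\ge n^{-C_0}\binom nk$. The monomials outside an initial ideal of $K_y$ form a simplicial complex on $\{1,\dots,n\}$. It has exactly $r_j(y)$ faces of cardinality $j$.

By double counting, $r_j(y)/\binom nj$ is nonincreasing in $j$. This gives the first inequality of Theorem A.

For a suitable integer $m=O_q(\log n)$,
$$\binom{n-m}k\le(1-k/n)^m\binom nk\le r_k(y),$$
and $n-m\ge k$ when $n$ is large. The Kruskal–Katona theorem now gives $r_j(y)\ge\binom{n-m}j$ for all $j\le k$. This is the second inequality. ∎

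## 6. Sharpness and low degrees

**Proof of Corollary B.** For $k=n/(q+1)-O_q(1)$, Stirling's formula gives $\binom nk\ge n^{-O_q(1)}\lambda_q^n$. Also $\binom{n-m}k\ge(1-mk/n)\binom nk$. The lower bounds now follow from Theorem A.

For the upper bounds, choose disjoint closed $p$-discs $D_0,\dots,D_q\subset S^p$. Let $V_l$ be the set of points of $(S^p)^n$ that have at most $n/(q+1)$ coordinates in $D_l$. These $q+1$ open sets cover $(S^p)^n$.

Represent the generator of $H^p(S^p)$ by a form supported in $D_l$. Then every product of more than $n/(q+1)$ generators vanishes on $V_l$.

A subordinate partition of unity defines a map to a $q$-simplex embedded in $Y$. Each fibre lies in some $V_l$. So $r_k(y)=0$ for all $y$ and all $k>n/(q+1)$, and the total rank is at most
$$\sum_{k\le n/(q+1)}\binom nk\le q^{n/(q+1)}(1+1/q)^n=\lambda_q^n.\qquad∎$$

**Proof of Proposition C.** Suppose that $r_k(y)<\binom{n-qk}k$ for all $y$. Take the cover $(O_\sigma)$ from Step 1 of §5.

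Since $p$ is odd, $R$ is an exterior algebra, and (1) is preserved by invertible linear changes of the $x_a$. After a generic change, the initial ideals of the finitely many $K_{y(\sigma)}$ are strongly stable [AHH]. This means that their monomials remain in the ideal when a variable is replaced by an absent variable of smaller index.

By counting, each of these initial ideals contains a weight $k$ monomial in $x_{qk+1},\dots,x_n$. It therefore contains all weight $k$ monomials in $x_1,\dots,x_b$, where $b=(q+1)k$. By triangularity, each $K_{y(\sigma)}$ maps onto the weight $k$ part of $R/(x_{b+1},\dots,x_n)$.

For $0\le h\le q$, put $m_h=x_{hk+1}\cdots x_{hk+k}$. Let $O^h$ be the union of the pairwise disjoint sets $O_\sigma$ with $\dim\sigma=h$. By the previous paragraph, there is a form $u_h$ on $O^h$ with $du_h\equiv m_h$ modulo $x_{b+1},\dots,x_n$.

Choose smooth functions $\chi_h$ supported in $O^h$ such that the interiors of the sets $\{\chi_h=1\}$ cover $M$. Then
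$$x_{b+1}\cdots x_n\prod_{h=0}^q\big(m_h-d(\chi_hu_h)\big)$$
vanishes at every point of $M$. But this form is cohomologous to $\pm x_1\cdots x_n$, contradicting (1). ∎
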